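\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\renewcommand{\P}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\fc}{\mathfrak c_d}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cP}{\mathcal P}
\newcommand{\sB}{\mathsf B}
\newcommand{\sG}{\mathsf G}
\newcommand{\Dim}{\mathrm{Dim}_{\mathbb H}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}

\title[Sharp asymptotics for the peaks of the PAM in 2D and 3D]{Sharp asymptotics for the peaks of the parabolic Anderson model in 2D and 3D with white noise potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
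Let $u$ solve the parabolic Anderson model $\partial_tu=\frac12\Delta u+\xi u$, $u(0,\cdot)\equiv1$, with $\xi$ a spatial white noise on $\R^2$ or $\R^3$. Ghosal and Yi found the macroscopic Hausdorff dimension of the peaks of $u(t,\cdot)$, and their height to leading order, for large $t$. We prove the dimension formula for all $t>0$ simultaneously and go beyond the leading order. An integral test decides exactly which heights are reached arbitrarily far from the origin, and the maximum over a large box has Gumbel fluctuations around an explicit centering. The main step is to compute the tail of the principal eigenvalue of the Anderson Hamiltonian up to a factor $1+o(1)$.

\medskip
\noindent{\it Keywords:} Parabolic Anderson model, Anderson Hamiltonian, macroscopic Hausdorff dimension, Laplace method, extreme values.

\noindent{\it AMS 2020 subject classification:} Primary 60H15; Secondary 60G70, 60H25, 35R60.
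\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the extreme values of the parabolic Anderson model (PAM)
\begin{equation}\label{eq:PAM}
\begin{cases}\partial_tu(t,x)=\frac12\Delta u(t,x)+\xi(x)u(t,x),& t>0,\ x\in\R^d,\\ u(0,x)=1,&x\in\R^d,\end{cases}
\end{equation}
where $d\in\{2,3\}$ and $\xi$ is a white noise on $\R^d$. The equation describes mass that diffuses and is created at the random rate $\xi$. Its generator $\frac12\Delta+\xi$ is the continuum Anderson Hamiltonian. Rare wells of the potential carry large eigenvalues of this operator, and they produce tall isolated peaks of $u$.

Both the equation and the operator need renormalisation. The equation was solved on the torus in \cite{GIP15,Hai14} and on the whole space in \cite{HL15,HL18}. The operator was constructed in \cite{AC15,GUZ20,Lab19}. We fix the normalisation in Section~\ref{sec:spec} and write $\lambda(B)$ for the largest Dirichlet eigenvalue in a cube $B$.

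The leading order of $\lambda(B)$ in large cubes is due to Chouk and van Zuijlen \cite{CvZ21} for $d=2$ and to Hsu and Labb\'e \cite{HsL23} for $d\le3$. Their tail bounds determine the exponent up to a factor $1\pm\eta$, and the fluctuations are the subject of conjectures in \cite{HsL23}. K\"onig, Perkowski and van Zuijlen \cite{KPZ22} deduced the long-time growth of the planar PAM. Khoshnevisan, Kim and Xiao \cite{KKX17} began the study of the peaks of intermittent fields through the macroscopic Hausdorff dimension $\Dim$ of Barlow and Taylor \cite{BT92} (see Appendix~\ref{app:dim}). For \eqref{eq:PAM} this was carried out by Ghosal and Yi \cite{GY23}, whose Theorem~1.1 we improve.

We first introduce the constants. Write $\|\cdot\|$ for the $L^2(\R^d)$ norm and $Q_L=(-L/2,L/2)^d$. Let $\Phi$ be the positive radial $H^1$ solution of $\frac12\Delta\Phi-\Phi+\Phi^3=0$, and put
\[
q=\Phi^2,\qquad p=2-\frac d2,\qquad \fc=\frac12\|q\|^2,\qquad \Theta_d=\frac{\Phi(0)\int\Phi}{\int\Phi^2}>1 .
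\]
All our results are expressed through the function
\begin{equation}\label{eq:T}
\cT(r)=A_d\,r^{\gamma_d}e^{-\fc r^p},\qquad \gamma_2=\frac32-\frac{\mathfrak c_2}{2\pi},\qquad\gamma_3=2,
\end{equation}
where $A_d\in(0,\infty)$ is given in \eqref{eq:A}. Numerically, $\mathfrak c_2\approx5.85$ and $\gamma_2\approx0.57$. The sets of peaks are
\[
\cP_t[f]=\{x:\ |x|\ge1,\ u(t,x)\ge e^{tf(|x|)}\},\qquad \cP_t(\alpha)=\cP_t[\alpha(\log\,\cdot\,)^{1/p}].
\]

\begin{theorem}[\bf Spatial multifractality and sharp asymptotics at all times]\label{thm:1}\
\begin{enumerate}
\item[(i)] Almost surely, $\Dim[\cP_t(\alpha)]=(d-\fc\alpha^p)\vee0$ for all $t>0$ and all $\alpha>0$.
\item[(ii)] Let $f:[1,\infty)\to(0,\infty)$ be nondecreasing and unbounded. If
\begin{equation}\label{eq:test}
\int_1^\infty x^{d-1}f(x)^{\gamma_d}e^{-\fc f(x)^p}\,dx
\end{equation}
is finite, then almost surely $\cP_t[f]$ is bounded for all $t>0$. If it is infinite, then almost surely $\cP_t[f]$ is unbounded for all $t>0$.
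\item[(iii)] Almost surely, for all $t>0$,
\[
\limsup_{|x|\to\infty}\frac{\fc\big(t^{-1}\log_+u(t,x)\big)^p-d\log|x|}{\log\log|x|}=
\begin{cases}\frac52-\frac{\mathfrak c_2}{2\pi},&d=2,\\ 5,&d=3.\end{cases}
\]
\end{enumerate}
\end{theorem}

Theorem~1.1 of \cite{GY23} gives the formula in (i) for fixed $\alpha$ and fixed $t\ge t_0(\alpha,d)$. It also gives $\limsup\log_+u(t,x)/(\log|x|)^{1/p}=t(d/\fc)^{1/p}$ for large $t$, which is the first-order content of (iii). The constant printed there is $2^{d/2}\fc$. That is the value for $\Delta+\xi$, and the factor $2^{-d/2}$ accounts for the $\frac12$ in \eqref{eq:PAM}. Parts (ii) and (iii) see what the dimension cannot. For example, at the critical level $\fc\alpha^p=d$ the set $\cP_t(\alpha)$ has dimension zero but is unbounded.

Our second result identifies the highest peak in a box up to a factor $1+o(1)$. Set
\[
M_L(t)=\sup_{x\in Q_L}u(t,x),\qquad b_L=d\log L+\frac{\gamma_d}p\log\Big(\frac{d\log L}{\fc}\Big)+\log A_d .
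\]

\begin{theorem}[\bf Fluctuations of the maximum]\label{thm:2}
As $L\to\infty$, $M_L(t)e^{-t\lambda(Q_L)}\to\Theta_d$ in probability, uniformly for $t$ in compact subsets of $(0,\infty)$. For every $t>0$, each of
\[
\fc\Big(\frac1t\log_+\frac{M_L(t)}{\Theta_d}\Big)^p-b_L\qquad\text{and}\qquad\fc\,\lambda(Q_L)_+^p-b_L
\]
converges in law to the Gumbel distribution, with distribution function $\exp(-e^{-x})$.
\end{theorem}

Both theorems rest on the following tail estimate.

\begin{theorem}[\bf Tail of the principal eigenvalue]\label{thm:3}
As $r\to\infty$, uniformly in $L\ge r$,
\[
\P\big(\lambda(Q_L)>r\big)=(1+o(1))\big(1-e^{-L^d\cT(r)}\big).
\]
\end{theorem}

In dimension one, the Gumbel law for the eigenvalue is due to McKean \cite{McK94}, and Dumaz and Labb\'e \cite{DL20} described the whole edge of the spectrum. Kim, Kim and Yi \cite{KKY26} recently obtained the tail with its prefactor, together with the $L^1$ norm of the eigenfunction on the tail event. These eigenvalue asymptotics come from the Riccati transform, which is not available for $d\ge2$. In higher dimensions, the prefactor for the density of states was predicted by non-rigorous instanton calculations \cite{ZL66,Car78,BP80}. To our knowledge, rigorous results for $d=2,3$ have been confined to the logarithmic scale \cite{CvZ21,HsL23,Mat22}. We do not treat the lower eigenvalues, nor the space-time peaks of \cite[Theorem~1.2]{GY23}.

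\subsection{Proof Ideas}
As in \cite{AC15,Lab19,HsL23}, scaling turns the event $\lambda>r$ into the event that $\frac12\Delta+\eps\xi$ has an eigenvalue above $1$, where $\eps\approx r^{-p/2}$.

\textbf{Step 1.} On a set $\cG$ of noises of probability at least $\frac12$, we conjugate the operator to a uniformly elliptic one. The new coefficients are almost constant, and they are holomorphic in the coupling constant (Section~\ref{sec:FK}). Transformations of this type appear in \cite{HL15,GUZ20,KPZ22,MvZ22,GY23}. This is the only step in which we work with regularity structures. By Gaussian isoperimetry, a rare noise is an element of $\cG$ plus an $L^2$ function of controlled norm, and that function is a regular perturbation. Compare \cite{FO10} for this use of isoperimetry.

\textbf{Step 2.} If the eigenvalue exceeds $1$, the $L^2$ function must be close to a translate of $q$. This gives a spectral gap and the shape of the eigenfunction, and hence $\sup u\approx\Theta_de^{t\lambda}$ (Section~\ref{sec:bounds}). The errors are negligible once $tr\gg\log r$, so $t$ need not be large.

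\textbf{Step 3.} We locate the well by a Kac--Rice type identity, a rigorous form of the collective coordinates of \cite{ZL66,Car78,BP80}. We then integrate out its depth using the Birman--Schwinger principle (Section~\ref{sec:tail}). Holomorphy gives a second-order expansion whose remainder is uniform in the mollification. The scheme is the Laplace method on Wiener space, applied to a singular equation with a nondegenerate minimiser by Friz and Klose \cite{FK22}. Here the volume grows and the minimiser is degenerate under translations.

\section{Spectrum of the Anderson Hamiltonian}\label{sec:spec}

A cube is a translate of some $Q_L$. For $y\in\R^d$ we write $q_y=q(\cdot-y)$ and $\Phi_y=\Phi(\cdot-y)$. Fix a smooth even probability density $\varrho$ supported in the unit ball, and let $\varrho_\delta=\delta^{-d}\varrho(\cdot/\delta)$. For a function or distribution $h$ we write $h_\delta=\varrho_\delta*h$. Positive constants $c,C$ may change from line to line.

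\subsection{The renormalised objects}
Let $G_0(x)=-\pi^{-1}\log|x|$ if $d=2$ and $G_0(x)=(2\pi|x|)^{-1}$ if $d=3$. Put $c_\delta=\int G_0\,(\varrho_\delta*\varrho_\delta)$ and $C_\delta=c_\delta+c'_\delta$, with $c'_\delta$ as in the next proposition. With $W$ a Brownian motion, let
\[
u_\delta(t,x)=\mathbf E_x\exp\Big(\int_0^t(\xi_\delta(W_\tau)-C_\delta)\,d\tau\Big).
\]
Let $\lambda_\delta(B)$ be the largest Dirichlet eigenvalue of $\frac12\Delta+\xi_\delta-C_\delta$ in $B$.

\begin{proposition}[\cite{HL15}, {\cite[Theorem 1.1]{HL18}}, {\cite[Theorem 1]{Lab19}}]\label{prop:conv}
One can take $c'_\delta=0$ if $d=2$, and $c'_\delta=\mathfrak b\log\frac1\delta+O(1)$ with a constant $\mathfrak b$ if $d=3$, so that the following limits exist in probability as $\delta\to0$: $u_\delta\to u$ locally uniformly on $(0,\infty)\times\R^d$, and $\lambda_\delta(B)\to\lambda(B)$ for every cube $B$.
\end{proposition}

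Adding a constant to $C_\delta$ would change $A_2$ and none of the other constants in our theorems. It follows from the proposition that $\lambda(B)$ increases with $B$, that its law is translation invariant, and that the eigenvalues of cubes at positive mutual distances are independent.

Write $\mathcal E_V(f)=\int(Vf^2-\frac12|\nabla f|^2)$. For smooth $\chi_k$ with $\sum\chi_k^2=1$ we have the IMS formula
\begin{equation}\label{eq:IMS}
\mathcal E_V(f)=\sum_k\mathcal E_V(\chi_kf)+\frac12\int f^2\sum_k|\nabla\chi_k|^2 .
\end{equation}

\subsection{The optimal well}
Let $\bar\Phi=\Phi/\|\Phi\|$. For the next statement see \cite{Lio84,Kwo89} and \cite[Section~2]{CGNT07}.

\begin{proposition}\label{prop:gs}
The function $\Phi$ is unique, smooth and radially decreasing. It decays exponentially, as do its derivatives. Moreover:
\begin{enumerate}
\item[(a)] $\|q\|\,\|f\|_{L^4}^2\le\frac12\|\nabla f\|^2+\|f\|^2$ for $f\in H^1(\R^d)$. If $f_n\ge0$, $\|f_n\|\to1$ and the difference of the two sides tends to $0$, then $\|f_n-\bar\Phi_{y_n}\|_{H^1}\to0$ for some $y_n\in\R^d$.
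\item[(b)] The operator $1-\frac12\Delta-3q$ has exactly one negative eigenvalue, and its kernel is spanned by $\partial_1\Phi,\dots,\partial_d\Phi$.
\end{enumerate}
\end{proposition}

Since $\Phi$ is the ground state of $\frac12\Delta+q$, with eigenvalue $1$, there is $c_0\in(0,\frac12)$ such that
\begin{equation}\label{eq:gap}
\mathcal E_q(f)\le(1-2c_0)\|f\|^2\qquad\text{for }f\perp\Phi .
\end{equation}
Let $\sG$ denote both $(1-\frac12\Delta)^{-1}$ and its convolution kernel, which lies in $L^2$. The operator $\sB=\Phi\sG\Phi$ is positive, injective and Hilbert--Schmidt. The equation for $\Phi$ gives $\sB q=q$ and $\sB\partial_jq=\frac13\partial_jq$. By (b) and the Birman--Schwinger principle, the eigenvalues of $\sB$ are
\[
1=\mu_0>\mu_1=\dots=\mu_d=\tfrac13>\mu_{d+1}\ge\mu_{d+2}\ge\dots>0 .
\]
Put $\sigma=\|\partial_1q\|$. We fix an orthonormal eigenbasis $(e_j)$ with $e_0=q/\|q\|$ and $e_j=-\partial_jq/\sigma$ for $1\le j\le d$. With $\mathfrak g=\lim_{x\to0}(\sG(x)-G_0(x))$, the constant in \eqref{eq:T} is
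\begin{equation}\label{eq:A}
A_d=\frac{\sigma^d\,e^{\mathfrak g\|\Phi\|^2-1-d/3}}{(2\pi)^{(d+1)/2}\|q\|}\prod_{j>d}e^{-\mu_j}\Big(\frac{1-\mu_j}{1-3\mu_j}\Big)^{1/2}.
\end{equation}
The product converges because $\sum\mu_j^2<\infty$. As a check, take $d=1$, where $\mathfrak g=\sG(0)$ and $\mu_j=2/((j+1)(j+2))$. Then \eqref{eq:A} gives $\sqrt2/\pi$, which is the constant of \cite{KKY26} after rescaling.

\subsection{Scaling}\label{sec:scaling}
For $s>1$ put $\eps=s^{-p/2}$. Let $\ell=1/(2\pi)$ if $d=2$ and $\ell=\mathfrak b/2$ if $d=3$. The field $\tilde\xi=s^{-d/4}\xi(\cdot/\sqrt s)$ is a white noise. The change of variables $x\mapsto\sqrt s\,x$ turns $\frac12\Delta+\xi_\delta-C_\delta$ into
\[
s\Big(\tfrac12\Delta+\eps\tilde\xi_{\tilde\delta}-\eps^2c_{\tilde\delta}-\eps^4\tilde c\Big)-\ell\log s,\qquad\tilde\delta=\delta\sqrt s .
\]
Here $\tilde c=0$ if $d=2$, and $\tilde c=c'_\delta-\ell\log s=\mathfrak b\log(1/\tilde\delta)+O(1)$ if $d=3$. All estimates below are uniform in this $O(1)$ term.

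In the rescaled picture we drop the tildes on $\xi$ and $\delta$, and we write
\[
V^z(\xi)=z\xi_\delta-z^2c_\delta-z^4\tilde c .
\]
Let $H_D=\frac12\Delta+V^\eps(\xi)$ with Dirichlet conditions on a cube $D$. Denote its eigenvalues by $\Lambda_1(D)>\Lambda_2(D)\ge\cdots$ and its positive normalised ground state by $\varphi$. If $u^B_\delta$ is the Dirichlet version of $u_\delta$ and $D=\sqrt sB$, then
\begin{equation}\label{eq:scale}
\lambda_\delta(B)=s\Lambda_1(D)-\ell\log s,\qquad u_\delta^B(t,x)=s^{-\ell t}\,(e^{stH_D}1)(\sqrt s\,x).
\end{equation}
For large $r$, let $s(r)\sim r$ solve $s-\ell\log s=r$. With $s=s(r)$, the event $\lambda_\delta(B)>r$ becomes $\Lambda_1(D)>1$.

In the rescaled picture we always have $0<\delta\le1$. ``For small $(\eps,\delta)$'' means for $\eps\le\eps_0$ and $\delta\le\delta_0(\eps)$. Likewise, $o(1)$ refers to letting first $\delta\to0$ and then $\eps\to0$.

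\section{Feynman--Kac Representation}\label{sec:FK}

We work in the rescaled picture. Put $R=\eps^{-20}$, so that $R\ge s^5$. Let $J\xi$ be the $R$-periodic extension of the restriction of $\xi$ to $Q_R$, and let
\[
F(y)=\langle\xi,q_y\rangle .
\]
We realise $\xi$ in a separable Banach space of distributions that contains $L^2$. The linear maps $\xi\mapsto\xi_\delta$, $(J\xi)_\delta$, $F$ are defined on a Borel subspace of full measure containing $L^2$, and we stay in that subspace. The next proposition is proved in Appendix~\ref{app:RS}.

\begin{proposition}[\bf Ground state transform]\label{prop:gauge}
For $\eps\le\eps_0$ and $\delta\le1$ there is a compact set $\cG$, with $\P(\xi\in\cG)\ge\frac12$, on which the following hold.
\begin{enumerate}
\item[(a)] There are holomorphic maps $z\mapsto\psi^z,\omega^z$ from $\{|z|<\eps^{1/4}\}$ to $C_b(\R^d;\mathbb C)$ with
\[
\|\psi^z-1\|_\infty+\|\omega^z\|_\infty\le|z|\eps^{-1/4}.
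\]
For real $z$ they are real, $\psi^z$ is smooth with bounded derivatives, and $(\frac12\Delta+V^z(J\xi))\psi^z=\omega^z$.
\item[(b)] $\|F\|_{C^2(Q_R)}\le\eps^{-1/4}$.
\end{enumerate}
\end{proposition}

Define $N(\xi)=\inf\{\|h\|:\xi-h\in\cG\}$. The infimum is attained when finite. Borell's inequality \cite{Bor75} gives
\begin{equation}\label{eq:borell}
\P(N>x)\le e^{-x^2/2},\qquad x\ge0 .
\end{equation}

Suppose that
\begin{equation}\label{eq:dec}
\xi=\xi'+h/\eps,\qquad\xi'\in\cG,\quad h\in L^2 .
\end{equation}
Let $\psi=\psi^\eps$ and $\omega=\omega^\eps$ be the functions attached to $\xi'$, so that $\|\psi-1\|_\infty+\|\omega\|_\infty\le\eps^{3/4}$. Put $U=\omega/\psi+h_\delta$. On $Q_{R-2}$ we have $V^\eps(\xi)=V^\eps(J\xi')+h_\delta$, and therefore
\begin{equation}\label{eq:conj}
\psi^{-1}\big(\tfrac12\Delta+V^\eps(\xi)\big)\psi=\mathcal A+U,\qquad\mathcal A=\tfrac12\psi^{-2}\nabla\cdot\psi^2\nabla .
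\end{equation}
In terms of forms, for $g\in H_0^1(Q_{R-2})$,
\begin{equation}\label{eq:form}
\mathcal E_{V^\eps(\xi)}(\psi g)=\int\psi^2\big(Ug^2-\tfrac12|\nabla g|^2\big).
\end{equation}
The Sobolev inequality on unit cubes gives
\begin{equation}\label{eq:sob}
\int|k|g^2\le C\sup_x\|k\|_{L^2(x+Q_1)}\,\|g\|_{H^1}^2 .
\end{equation}

Let $X$ be the diffusion with generator $\mathcal A$. Since $\frac12\le\psi\le2$, its transition density obeys the Nash--Aronson bound
\begin{equation}\label{eq:aronson}
P_\tau(x,x')\le C\tau^{-d/2}e^{-|x-x'|^2/(C\tau)},
\end{equation}
with $C$ depending only on $d$; see \cite[Section~4.3]{Str08}. In particular $\|P_\tau\|_{L^2\to L^\infty}\le C\tau^{-d/4}$.

\begin{lemma}\label{lem:FK}
Suppose $\eps N(\xi)\le M$. There is $C=C(M)$ such that $\|e^{H_D}\|_{L^2\to L^\infty}\le C$ for every cube $D\subset Q_{R-2}$, and for all $x$ and all $T,l>0$,
\begin{equation}\label{eq:exit}
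\mathbf E_x\Big[e^{\int_0^TV^\eps(\xi)(W_\tau)d\tau};\ W_{[0,T]}\subset Q_{R-2},\ \sup_{\tau\le T}|W_\tau-x|_\infty\ge l\Big]\le Ce^{CT-l^2/(CT)} .
\end{equation}
\end{lemma}

\begin{proof}
Use \eqref{eq:dec} with $\|h\|\le M$. Let $Y$ be a bounded functional of the path on $[0,T]$ that vanishes on paths leaving $Q_{R-2}$. By \eqref{eq:conj} and Girsanov's theorem,
\[
\mathbf E_x\big[e^{\int_0^TV^\eps(\xi)(W_\tau)d\tau}Y(W)\big]=\psi(x)\,\mathbf E_x\big[e^{\int_0^TU(X_\tau)d\tau}\psi(X_T)^{-1}Y(X)\big].
\]
By \eqref{eq:aronson}, $\sup_x\mathbf E_x\int_0^T|U(X_\tau)|d\tau\le C(T+MT^{1-d/4})$. Khasminskii's lemma then gives $\mathbf E_xe^{2\int_0^T|U(X_\tau)|d\tau}\le Ce^{CT}$. By Cauchy--Schwarz, the expression above is at most $Ce^{CT}(\mathbf E_xY(X)^2)^{1/2}$. The first claim follows with $T=1$ from \eqref{eq:aronson}. The second follows from $\mathbf P_x(\sup_{\tau\le T}|X_\tau-x|_\infty\ge l)\le Ce^{-l^2/(CT)}$, a consequence of \eqref{eq:aronson} and the strong Markov property.
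\end{proof}

\section{Asymptotic bounds for the PAM}\label{sec:bounds}

The main result of this section compares peaks with eigenvalues, outside an event much rarer than $\{\lambda(B)>r\}$. It is stated in the original variables.

\begin{proposition}\label{prop:comp}
Fix a compact interval $I\subset(0,\infty)$ and $\eta>0$. There is $\eta_0>0$ with the following property for all large $r$. Let $B$ be a cube of side at most $r^3$, and let $B^+$ be the concentric cube whose side is longer by $2r$. Outside an event of probability at most $e^{-(\fc+\eta_0)r^p}$, we have for all $t\in I$
\begin{align}
\sup_Bu(t,\cdot)&\le e^{\eta}\Theta_d\,e^{t(\lambda(B^+)\vee r)},\label{eq:up}\\
\sup_Bu(t,\cdot)&\ge e^{-\eta}\Theta_d\,e^{t\lambda(B)}\qquad\text{if }\lambda(B)>r.\label{eq:low}
\end{align}
\end{proposition}

\subsection{The shape of a deep well}

\begin{lemma}\label{lem:shape}
For every $\eta>0$ there is $\eta'\in(0,c_0/2)$ such that the following holds for small $(\eps,\delta)$. Let $D\subset Q_{R/4}$ be a cube. Suppose that \eqref{eq:dec} holds with $\|h\|\le\|q\|+\eta'$, and that $\Lambda_1(D)\ge1-\eta'$. Then
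\[
\|h-q_y\|\le\eta,\qquad\Lambda_2(D)\le1-c_0,\qquad\big|\,\|\varphi\|_\infty\|\varphi\|_{L^1}-\Theta_d\big|\le\eta,
\]
for some $y$ whose distance to $D$ is at most a constant depending only on $d$.
\end{lemma}

\begin{proof}
It suffices to take any sequence of such data with $\eta',\eps,\delta\to0$ and to prove the conclusions with $\eta=o(1)$. Put $g=\varphi/\psi$, extended by zero, so that $\|g\|\to1$. From \eqref{eq:form} and the Gagliardo--Nirenberg inequality, $\|\nabla g\|^2\le C+C\|\nabla g\|^{d/2}$. So $g$ is bounded in $H^1$. By \eqref{eq:form} and Proposition~\ref{prop:gs}(a),
\[
\tfrac12\|\nabla g\|^2+\Lambda_1=\int h_\delta g^2+o(1)\le\|q\|\,\|g\|_{L^4}^2+o(1)\le\tfrac12\|\nabla g\|^2+1+o(1).
\]
As $\Lambda_1\ge1-o(1)$, both inequalities are asymptotically equalities. Hence $\Lambda_1\to1$ and $\|g-\bar\Phi_y\|_{H^1}\to0$ for suitable $y$. Since $g$ is supported in $\bar D$, the point $y$ lies within a fixed distance of $D$. It also follows that $\langle h_\delta,q_y\rangle\to\|q\|^2$, and then $\langle h,q_y\rangle\to\|q\|^2$ because $\varrho_\delta*q\to q$. The norms of $h$ and $h_\delta$ are at most $\|q\|+o(1)$, so $\|h-q_y\|+\|h_\delta-q_y\|\to0$.

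\emph{The gap.} Take a convex combination of \eqref{eq:gap} and $\mathcal E_q(f)\le\|q\|_\infty\|f\|^2-\frac12\|\nabla f\|^2$. It gives $\mathcal E_{q_y}(f)\le(1-\frac32c_0)\|f\|^2-c\|\nabla f\|^2$ for $f\perp\Phi_y$. By \eqref{eq:sob}, the form in \eqref{eq:form} differs from $\mathcal E_{q_y}$ by $o(1)\|\cdot\|_{H^1}^2$. The min-max principle yields $\Lambda_2\le1-c_0$.

\emph{The supremum.} Lemma~\ref{lem:FK} and $\varphi=e^{-\Lambda_1}e^{H_D}\varphi$ give $\|g\|_\infty\le C$. So $(U-\Lambda_1)g$ is bounded in $L^2$. Let $P^D$ be the semigroup of $X$ killed outside $D$. Since $\mathcal Ag=(\Lambda_1-U)g$ in $D$, for every $T>0$,
\[
g=P^D_Tg+\int_0^TP^D_\tau[(U-\Lambda_1)g]\,d\tau\le\bar\Phi(0)+CT^{-d/4}\|g-\bar\Phi_y\|+CT^{1-d/4}.
\]
Taking $T$ small shows $\limsup\|g\|_\infty\le\bar\Phi(0)$. Convergence in $L^2$ gives $\liminf\|g\|_\infty\ge\bar\Phi(0)$.

\emph{The integral.} We have $g=\int_0^\infty e^{-\Lambda_1\tau}P^D_\tau[Ug]\,d\tau$, and $P^D_\tau$ is a contraction of $L^1(\psi^2dx)$. Thus
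\[
\Lambda_1\int\psi^2g\le\int\psi^2|U|g\le o(1)\int\psi^2g+\int q\bar\Phi+o(1).
\]
Integrating the equation for $\Phi$ gives $\int q\bar\Phi=\int\bar\Phi$. So $\limsup\int g\le\int\bar\Phi$, and Fatou's lemma gives the matching lower bound. Finally, $\bar\Phi(0)\int\bar\Phi=\Theta_d$ and $\psi\to1$ uniformly.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:comp}}
We may centre $B$ at the origin. Failure of \eqref{eq:up} or \eqref{eq:low} for some $t\in I$ is an open condition on $(u,\lambda(B),\lambda(B^+))$. By Proposition~\ref{prop:conv}, it is therefore enough to treat $u_\delta$ and $\lambda_\delta$ for all $\delta$ that are small depending on $r$.

\emph{The Dirichlet solution.} Rescale with $s=s(r)$. Let $D$ be $\sqrt sB$ or $\sqrt sB^+$, and let $T=st$. Take $\eta'$ from Lemma~\ref{lem:shape}, applied with a sufficiently small tolerance. By \eqref{eq:borell}, the event $\eps N\le\|q\|+\eta'$ fails with probability at most $e^{-(\fc+2\eta_0)r^p}$, for some $\eta_0>0$. On this event Lemma~\ref{lem:FK} gives
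\[
\|e^{TH_D}1\|_\infty\le C|D|^{1/2}e^{(T-1)\Lambda_1},\qquad
\big\|e^{TH_D}1-e^{T\Lambda_1}\|\varphi\|_{L^1}\varphi\big\|_\infty\le C|D|^{1/2}e^{(T-1)\Lambda_2}.
\]
Here $|D|$ is polynomial in $s$, while $T\ge cs$. If $\Lambda_1<1-\eta'$, the first bound is at most $e^T$ for large $r$. If $\Lambda_1\ge1-\eta'$, the second bound and Lemma~\ref{lem:shape} show that $\|e^{TH_D}1\|_\infty$ is within a factor $e^{\pm\eta/2}$ of $\Theta_de^{T\Lambda_1}$. By \eqref{eq:scale} and $u_\delta\ge u^B_\delta$, this proves \eqref{eq:low}. It also proves \eqref{eq:up}, with $\eta/2$ in place of $\eta$, for $u_\delta^{B^+}$.

\emph{Paths that leave $B^+$.} Put $s_j=2^jr$. For $x\in B$ we have $u_\delta-u_\delta^{B^+}\le\sum_{j\ge0}\mathcal U_j$, where
\[
\mathcal U_j(t,x)=\mathbf E_x\Big[e^{\int_0^t(\xi_\delta(W_\tau)-C_\delta)d\tau};\ s_j\le\sup_{\tau\le t}|W_\tau-x|_\infty<2s_j\Big].
\]
These paths stay in the cube of side $r^3+4s_j$. Let $M=\|q\|+1$. We claim that, outside an event of probability $e^{-M^2s_j^p/2}$,
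\begin{equation}\label{eq:Uj}
\mathcal U_j(t,x)\le Ce^{Cs_j-s_j^2/C}\qquad\text{for all }t\in I,\ x\in B .
\end{equation}
If $\delta\sqrt{s_j}\le1$, rescale with $s=s_j$ and apply \eqref{eq:borell} and \eqref{eq:exit} with $T=s_jt$ and $l=s_j^{3/2}$. If $\delta\sqrt{s_j}>1$, then $\xi_\delta$ has variance at most $Cs_j^{d/2}$, and its supremum over the cube has mean at most $Cs_j^{d/4}\sqrt{\log s_j}$. By Gaussian concentration this supremum is at most $C's_j$ with the required probability. Since $C_\delta\ge0$ for small $\delta$, \eqref{eq:Uj} then follows from the Brownian exit estimate.

Summing over $j$, we get $u_\delta-u_\delta^{B^+}\le1$ on $I\times B$ outside an event of probability $2e^{-M^2r^p/2}$. As $M^2/2>\fc$, the proposition follows after decreasing $\eta_0$. \qed

\section{Tail of the principal eigenvalue: Proof of Theorem~\ref{thm:3}}\label{sec:tail}

Until the last subsection we work in the rescaled picture. For $y\in Q_{R/2}$ define
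\[
a_y=\eps F(y)/\|q\|^2,\qquad\zeta_y=\xi-a_yq_y/\eps .
\]
The variable $a_y$ is centred Gaussian with variance $\eps^2/\|q\|^2$, and it is independent of $\zeta_y$. Fix a smooth probability density $\theta$ supported in the unit ball. For a small constant $\eta>0$ put
\[
E_y=\{|a_y-1|\le\eta,\ \eps N(\zeta_y)\le\eta\},\qquad w_y=\theta(\nabla F(y))\,|\det\nabla^2F(y)| .
\]

\subsection{Locating the well}

\begin{lemma}\label{lem:count}
For every sufficiently small $\eta$ there is $\eta_1>0$ such that, for small $\eps$:
\begin{enumerate}
\item[(a)] $\int_{Q_{R/2}}\one_{E_y}w_y\,dy\le1$;
\item[(b)] if \eqref{eq:dec} holds with $\|h-q_x\|\le\eta_1$ for some $x\in Q_{R/3}$, then $\int_{|y-x|\le1}\one_{E_y}w_y\,dy\ge1$.
\end{enumerate}
\end{lemma}

\begin{proof}
The function $\Gamma(x)=\langle q,q_x\rangle$ vanishes at infinity and has its unique maximum at $0$, where $\nabla^2\Gamma(0)=-\sigma^2\mathrm{Id}$. Fix $r_0\le1$ such that $\nabla^2\Gamma\le-\frac12\sigma^2\mathrm{Id}$ on the ball of radius $r_0$. Under \eqref{eq:dec}, Proposition~\ref{prop:gauge}(b) gives
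\begin{equation}\label{eq:C2}
\|\eps F-\Gamma(\cdot-x)\|_{C^2(Q_R)}\le\eps^{3/4}+C\|h-q_x\| .
\end{equation}

(a) Suppose $E_x$ occurs for some $x$. Then \eqref{eq:dec} holds with $\|h-q_x\|\le C\eta$. If $E_y$ also occurs, \eqref{eq:C2} gives $\Gamma(y-x)\ge\Gamma(0)-C\eta$. So $|y-x|\le r_0$ when $\eta$ is small. On that ball $F$ is strictly concave by \eqref{eq:C2}, so $\nabla F$ is injective. The change of variables $y\mapsto\nabla F(y)$ bounds the integral by $\int\theta=1$.

(b) We have $|a_y-1|\le C(\eps^{3/4}+\|h-q_y\|)$ and $\eps N(\zeta_y)\le\|h-a_yq_y\|$. So there is $r_1\le1$, depending only on $\eta$, such that $E_y$ occurs for all $|y-x|\le r_1$ once $\eta_1$ and $\eps$ are small. Decrease $\eta_1$ if necessary, and let $|b|\le1$. By \eqref{eq:C2}, the function $F(y)-b\cdot y$ is larger at $x$ than on the sphere $|y-x|=r_1$. It therefore has a critical point inside. So the image of this ball under $\nabla F$ contains the support of $\theta$, and the area formula gives the claim.
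\end{proof}

\subsection{The critical depth of the well}
Fix $y\in Q_{R/2}$ and $|\beta|\le1$. In this subsection and the next, $\sB$ and $e_j$ are translated by $y$. Let $\Pi$ be the projection onto $q_y^\perp$, and write $\zeta=\zeta_y$ and $\hat\zeta=(J\zeta)_\delta$. Define
\[
\mathsf A=1+\beta\eps^2-\tfrac12\Delta-V^\eps(J\zeta)\qquad\text{on }L^2(\R^d),
\]
\begin{equation}\label{eq:Seps}
S_\eps=\eps^{-1}\langle\hat\zeta,q_y\rangle+\langle\hat\zeta,\sB\hat\zeta\rangle-(c_\delta+\beta)\|\Phi\|^2+\big\|(1-\sB)^{-1/2}\Pi\sB\hat\zeta\big\|^2 .
\end{equation}

\begin{lemma}\label{lem:exp}
Let $\eta$ and $\eps$ be sufficiently small, and suppose $\eps N(\zeta)\le\eta$. Then $\mathsf A\ge\frac34$, and the largest eigenvalue $\mu^\beta_y$ of $\Phi_y\mathsf A^{-1}\Phi_y$ satisfies
\begin{equation}\label{eq:rem}
\Big|\frac{\|q\|^2}{\eps^2}(\mu_y^\beta-1)-S_\eps\Big|\le C\big(\eps^{1/4}+\eps N(\zeta)^3\big),
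\end{equation}
where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Write $\zeta=\xi'+k/\eps$ with $\xi'\in\cG$ and $\|k\|=\eps N(\zeta)$. Put $\kappa=\eps^{3/4}+\|k\|$. For complex $z$ with $|z|<1/\kappa$, let $\psi=\psi^{z\eps}$ and $\omega=\omega^{z\eps}$ be attached to $\xi'$, and set
\[
\mathcal L_zg=-\tfrac12\nabla\cdot(\psi^2\nabla g)+\big[\psi^2\big(1+z^2\beta\eps^2-z(Jk)_\delta\big)-\psi\omega\big]g .
\]
By Proposition~\ref{prop:gauge}(a) and \eqref{eq:sob}, $\mathcal L_z:H^1\to H^{-1}$ is holomorphic in $z$. Its distance to $\mathcal L_0=1-\frac12\Delta$ is at most $C|z|\kappa$. So there is $c>0$ such that, on $|z|\le c/\kappa$, the operator
\[
\sB(z)=\Phi_y\psi\,\mathcal L_z^{-1}\psi\,\Phi_y
\]
is holomorphic and $\|\sB(z)-\sB\|\le\frac1{10}$. The simple eigenvalue $1$ of $\sB$ is at distance $\frac23$ from the rest of the spectrum. It therefore continues to a bounded holomorphic eigenvalue $\mu(z)$ on this disc. If $\kappa\le c/2$, Cauchy's estimates give
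\begin{equation}\label{eq:cauchy}
|\mu(1)-1-\mu'(0)-\tfrac12\mu''(0)|\le C\kappa^3 .
\end{equation}

For real $z$, the equation for $\psi$ shows that
\[
\psi^{-1}\mathcal L_z\psi^{-1}=1-\tfrac12\Delta-z\eps\hat\zeta+z^2\eps^2(c_\delta+\beta)+z^4\eps^4\tilde c .
\]
At $z=1$ this is $\mathsf A$. Hence $\mathsf A\ge\frac34$ for small $\kappa$, and $\mu(1)=\mu_y^\beta$. Since $\hat\zeta$ is a bounded function, the resolvent expansion at $z=0$ gives $\sB(z)=\sB+z\eps\sB_1+z^2\eps^2\sB_2+O(z^3)$, where
\[
\sB_1=\Phi_y\sG\hat\zeta\sG\Phi_y,\qquad\sB_2=\Phi_y\sG\hat\zeta\sG\hat\zeta\sG\Phi_y-(c_\delta+\beta)\Phi_y\sG^2\Phi_y .
\]
Second-order perturbation theory gives
\[
\mu'(0)=\eps\langle e_0,\sB_1e_0\rangle,\qquad\tfrac12\mu''(0)=\eps^2\big(\langle e_0,\sB_2e_0\rangle+\|(1-\sB)^{-1/2}\Pi\sB_1e_0\|^2\big).
\]
We have $\sG(\Phi_ye_0)=\Phi_y/\|q\|$, and hence $\sB_1e_0=\sB\hat\zeta/\|q\|$. Substituting, $\mu'(0)+\frac12\mu''(0)=\eps^2S_\eps/\|q\|^2$. Now \eqref{eq:rem} follows from \eqref{eq:cauchy}.
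\end{proof}

By the Birman--Schwinger principle, for $a>0$,
\begin{equation}\label{eq:BS}
a\mu_y^\beta>1\iff\sup\operatorname{spec}\big(\tfrac12\Delta+V^\eps(J\zeta_y)+aq_y\big)>1+\beta\eps^2 .
\end{equation}

Let $g_j=\langle\xi,e_j\rangle$; these are independent standard Gaussians. Put
\[
S=\sum_{j\ge1}\Big(\frac{\mu_j}{1-\mu_j}g_j^2-\mu_j\Big)-1+(\mathfrak g-\beta)\|\Phi\|^2 .
\]
The series converges in $L^2(\P)$ because $\sum\mu_j^2<\infty$.

\begin{lemma}\label{lem:S}
Uniformly in $y$, $\E|S_\eps-S|^2=o(1)$. Consequently $\E e^{n|S_\eps-S|}=1+o(1)$ for each $n$.
\end{lemma}

\begin{proof}
Regard $J$ as the map that restricts to $Q_R$ and then extends periodically, and $\varrho_\delta$ as a convolution operator. Then $\hat\zeta=\varrho_\delta J\Pi\xi$. Split $\R^d$ into the cells $Q_R+nR$, $n\in\Z^d$. On the cell with index $n\ne0$, and on its unit neighbourhood, $\Phi_y\le Ce^{-c|n|R}$. Since $\sG\in L^2$, summing over the cells gives
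\[
\|J^*\varrho_\delta\sB\varrho_\delta J-\sB\|_{HS}+\|\sB\varrho_\delta J-\sB\|_{HS}+\|J^*\varrho_\delta q_y-q_y\|\le Ce^{-cR}+o_\delta(1),
\]
where $o_\delta(1)\to0$ as $\delta\to0$, uniformly in $y$. As $\langle\zeta,q_y\rangle=0$, the first term of \eqref{eq:Seps} tends to $0$ in $L^2(\P)$. The last term is within $o(1)$ of $\sum_{j\ge1}\mu_j^2g_j^2/(1-\mu_j)$. The centred version of the second term is within $o(1)$ of $\sum_{j\ge1}\mu_j(g_j^2-1)$.

It remains to find the mean of the second term. We have $\xi=\zeta+g_0e_0$ with independent summands, and $(J\xi)_\delta$ has covariance $\sum_n(\varrho_\delta*\varrho_\delta)(\cdot+nR)$. Hence
\[
\E\langle\hat\zeta,\sB\hat\zeta\rangle=\sum_{n\in\Z^d}\int\sG(x)\,(\Phi*\Phi)(x)\,(\varrho_\delta*\varrho_\delta)(x+nR)\,dx-\big\langle(Je_0)_\delta,\sB(Je_0)_\delta\big\rangle .
\]
The last inner product is $1+o(1)$, and the terms $n\ne0$ add up to $o(1)$. Since $(\Phi*\Phi)(x)=\|\Phi\|^2+O(|x|^2)$, the term $n=0$ equals $(c_\delta+\mathfrak g)\|\Phi\|^2+o(1)$. Adding up proves the first claim. The second follows by hypercontractivity, because $S_\eps-S$ lies in the Wiener chaoses of order at most two.
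\end{proof}

\subsection{The Laplace asymptotics}

\begin{proposition}\label{prop:laplace}
Let $\pi_\eps=A_d\,\eps^{1-d}e^{-\fc/\eps^2}$. For every sufficiently small $\eta$ and every $|\beta|\le1$, uniformly in $y\in Q_{R/2}$,
\[
\E\big[w_y;\ E_y,\ a_y\mu_y^\beta>1\big]=(1+o(1))\,e^{-\beta\|\Phi\|^2}\pi_\eps .
\]
\end{proposition}

\begin{proof}
Write $\mu=\mu^\beta_y$ and $g=(g_1,\dots,g_d)$. Then $\nabla F(y)=\sigma g$ is a function of $\zeta$. Also $\eps\nabla^2F(y)=-a_y\sigma^2\mathrm{Id}+\eps\mathsf H$, where $\mathsf H=\langle\zeta,\nabla^2q_y\rangle$ has a fixed Gaussian law. Condition on $\zeta$ and integrate over $a_y$. The expectation becomes $\eps^{1-d}e^{-\fc/\eps^2}\,\E Y_\eps$, with
\[
Y_\eps=\theta(\sigma g)\,\one_{\{\eps N(\zeta)\le\eta\}}\,\frac{\|q\|}{\sqrt{2\pi}\,\eps^2}\int_{\{|a-1|\le\eta,\ a>1/\mu\}}\big|\det(a\sigma^2\mathrm{Id}-\eps\mathsf H)\big|\,e^{-\fc(a^2-1)/\eps^2}\,da .
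\]

\emph{Convergence.} We have $N(\zeta)\le N(\xi)+|g_0|$, so \eqref{eq:borell} gives $\E e^{N(\zeta)^2/16}\le C$. By Lemmas~\ref{lem:exp} and~\ref{lem:S}, $\|q\|^2\eps^{-2}(1/\mu-1)+S\to0$ in probability. Substitute $a=1+\eps^2x/\|q\|^2$, so that $\fc(a^2-1)/\eps^2=x+\eps^2x^2/(2\|q\|^2)$. We obtain
\[
Y_\eps-\frac{\sigma^{2d}}{\sqrt{2\pi}\,\|q\|}\,\theta(\sigma g)\,e^S\longrightarrow0\qquad\text{in probability.}
\]

\emph{Uniform integrability.} On $\{\eps N(\zeta)\le\eta\}$ the matrix $\eps\mathsf H$ is bounded, by Proposition~\ref{prop:gauge}(b). Use $a^2-1\ge2(a-1)$, then $1-1/\mu\le\mu-1$, and then \eqref{eq:rem} with $\eps N(\zeta)^3\le\eta N(\zeta)^2$. This gives
\[
Y_\eps\le C\,\theta(\sigma g)\exp\big(S+|S_\eps-S|+C\eta N(\zeta)^2\big).
\]
The factor $\theta(\sigma g)$ keeps $g_1,\dots,g_d$ bounded. For $j>d$ we have $\mu_j/(1-\mu_j)\le\mu_{d+1}/(1-\mu_{d+1})<\frac12$. Therefore $\theta(\sigma g)e^S$ has a finite moment of some order greater than $1$. By H\"older's inequality and Lemma~\ref{lem:S}, if $\eta$ is small enough, $Y_\eps$ is bounded in $L^{p'}(\P)$ for some $p'>1$.

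\emph{The limit.} All the bounds above are uniform in $y$, and the law of $(g,S)$ does not depend on $y$. We have
\[
\E\big[\theta(\sigma g)e^{|g|^2/2}\big]=(2\pi)^{-d/2}\sigma^{-d},\qquad
\E\exp\Big(\frac{\mu_jg_j^2}{1-\mu_j}\Big)=\Big(\frac{1-\mu_j}{1-3\mu_j}\Big)^{1/2}\quad(j>d).
\]
Comparing with \eqref{eq:A}, we find $\E Y_\eps=A_de^{-\beta\|\Phi\|^2}+o(1)$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:3}}
\emph{The range $r\le L\le r^3$.} Here $L^d\cT(r)\to0$, so we must show
\begin{equation}\label{eq:small}
\P(\lambda(Q_L)>r)=(1+o(1))L^d\cT(r).
\end{equation}
Rescale with $s=s(r)$. The cube $D=\sqrt sQ_L$ lies in $Q_{R/4}$ and has side at least $\frac12\eps^{-3}$. Fix $\beta\in(0,1]$ and a small $\eta$. On $D$ we have
\[
V^\eps(\xi)=V^\eps(J\zeta_y)+a_y\,\varrho_\delta*q_y,
\]
and $\|\varrho_\delta*q-q\|_\infty\le\eps^3$ for small $(\eps,\delta)$.

For the upper bound, take $\eta_1$ from Lemma~\ref{lem:count}, and take $\eta'$ from Lemma~\ref{lem:shape} with tolerance $\eta_1$. Let $D'$ be a neighbourhood of $D$ of a suitable fixed width. By these two lemmas, $\int_{D'}\one_{E_y}w_y\,dy\ge1$ on $\{\Lambda_1(D)>1,\ \eps N\le\|q\|+\eta'\}$. By \eqref{eq:BS}, $a_y\mu_y^{-\beta}>1$ on $E_y\cap\{\Lambda_1(D)>1\}$. So \eqref{eq:borell} and Proposition~\ref{prop:laplace} give
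\begin{align*}
\P(\Lambda_1(D)>1)&\le e^{-(\|q\|+\eta')^2/(2\eps^2)}+\int_{D'}\E[w_y;E_y,\ a_y\mu_y^{-\beta}>1]\,dy\\
&\le(1+o(1))\,e^{\beta\|\Phi\|^2}|D|\pi_\eps .
\end{align*}

For the lower bound, let $D''$ consist of the points of $D$ at distance more than $2\eps^{-2}$ from $\partial D$. Suppose that $y\in D''$, that $E_y$ occurs, and that $a_y\mu_y^\beta>1$. Apply \eqref{eq:IMS} to the operator in \eqref{eq:BS}, with two functions $\chi_1,\chi_2$. We choose $\chi_1$ supported in $D$, $\chi_2$ vanishing within distance $\eps^{-2}$ of $y$, and $|\nabla\chi_k|\le C\eps^2$. Since $\mathsf A\ge\frac34$ and $a_yq_y\le\frac14$ on the support of $\chi_2$, the form at $\chi_2f$ is at most $\frac34\|\chi_2f\|^2$. Thus
\[
1+\beta\eps^2<\max\{\Lambda_1(D)+2\eps^3,\tfrac34\}+C\eps^4 ,
\]
and so $\Lambda_1(D)\ge1+\beta\eps^2/2$. Lemma~\ref{lem:count}(a) and Proposition~\ref{prop:laplace} now give
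\[
\P\big(\Lambda_1(D)\ge1+\beta\eps^2/2\big)\ge\int_{D''}\E[w_y;E_y,\ a_y\mu_y^\beta>1]\,dy\ge(1-o(1))\,e^{-\beta\|\Phi\|^2}|D|\pi_\eps .
\]

The first of these events is open and the second is closed, so both bounds pass to the limit $\delta\to0$. Letting $\beta\to0$ afterwards, we obtain
\[
\P(\lambda(Q_L)>r)\sim|D|\pi_\eps=L^dA_d\,s^{d/2+(d-1)p/2}e^{-\fc s^p}.
\]
If $d=2$, the power of $s$ is $\frac32$ and $s=r+\frac1{2\pi}\log r+o(1)$. If $d=3$, the power is $2$ and $\sqrt s=\sqrt r+o(1)$. This proves \eqref{eq:small}.

\emph{The range $L>r^3$.} Put $\tau=L^d\cT(r)$. Split $Q_L$ into congruent cubes $B_i$ with side in $[r^2,2r^2]$. Let $B_i^-$ be the concentric cube whose side is shorter by $2$, and put $\lambda^\circ=\max_i\lambda(B_i^-)$.

Next consider the cubes $rk+Q_{2r}$, $k\in\Z^d$, that meet $Q_{L+2r}$ and are contained in no $B_i^-$. There are at most $CL^dr^{-d-1}$ of them. Let $\lambda^\partial$ be the largest of their principal eigenvalues. Apply \eqref{eq:IMS} with a partition subordinate to all the cubes $rk+Q_{2r}$, and let $\delta\to0$. This gives
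\begin{equation}\label{eq:tile}
\lambda^\circ\le\lambda(Q_L)\le\lambda(Q_{L+2r})\le(\lambda^\circ\vee\lambda^\partial)+C_1r^{-2}.
\end{equation}
Let $r'$ be $r$ or $r-C_1r^{-2}$; in both cases $\cT(r')\sim\cT(r)$. By \eqref{eq:small} and independence,
\begin{equation}\label{eq:tile2}
\P(\lambda^\circ>r')=1-e^{-(1+o(1))\tau}=(1+o(1))(1-e^{-\tau}),\qquad\P(\lambda^\partial>r')\le C\tau/r .
\end{equation}
If $\tau\le\sqrt r$, then $\tau/r=o(1-e^{-\tau})$ and the theorem follows from \eqref{eq:tile}. If $\tau>\sqrt r$, the lower bound $\P(\lambda^\circ>r)$ already tends to $1$. \qed

\section{Spatial Multifractality and Asymptotics: Proof of Theorem~\ref{thm:1}}

It suffices to prove each statement simultaneously for $t$ in a fixed compact interval $I\subset(0,\infty)$. We use the following two estimates.

\begin{proposition}\label{prop:peaks}\
\begin{enumerate}
\item[(a)] For large $r$ and every cube $B$ of side $r^2$,
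\[
\P\big(\sup_Bu(t,\cdot)\ge e^{tr}\text{ for some }t\in I\big)\le Cr^{2d}\cT(r).
\]
\item[(b)] For each $\eta>0$ there are $r_*,\tau_*$ with the following property. Let $B_1,\dots,B_n$ be cubes at positive mutual distances, with sides $r_i^2$. Suppose $r_i\ge r_*$ and $\sum_ir_i^{2d}\cT(r_i)\ge\tau_*$. Then, with probability at least $1-\eta$, there is $i$ such that $\sup_{B_i}u(t,\cdot)>e^{tr_i}$ for all $t\in I$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Choose $b>0$ with $e\Theta_d<e^{tb}$ on $I$, and apply Proposition~\ref{prop:comp} with $\eta=1$ at level $r-b$. Outside the exceptional event, the event in question forces $\lambda(B^+)>r-b$. Now use \eqref{eq:small} and $\cT(r-b)\le C\cT(r)$.

(b) Let $\Omega_i=\{\lambda(B_i)>r_i\}$. Let $\Omega_i'$ be $\Omega_i$ minus the exceptional event of Proposition~\ref{prop:comp}, applied with tolerance $\log\Theta_d>0$. On $\Omega'_i$ the desired bound holds in $B_i$. As $r_*\to\infty$, we have $\P(\Omega'_i)\sim\P(\Omega_i)\sim r_i^{2d}\cT(r_i)$ uniformly in $i$. Put $Z=\sum\one_{\Omega'_i}$. The $\Omega_i$ are independent, so $\E Z^2\le\E Z+(\sum\P(\Omega_i))^2$. Hence $\P(Z>0)\ge(\E Z)^2/\E Z^2$, which tends to $1$ as $r_*,\tau_*\to\infty$.
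\end{proof}

The sets $\cP_t(\alpha)$ decrease in $\alpha$, and the formula in (i) is continuous in $\alpha$. So it is enough to prove (i) for each rational $\alpha$.

\subsection{Proof of the lower bound in Theorem~\ref{thm:1}(i)}
Suppose $\fc\alpha^p<d$, and fix $b\in(\fc\alpha^p/d,1)$. The shell $\mathbb S_n$ contains at least $ce^{nd(1-b)}$ disjoint cubes of side $e^{nb}$, which we call cells. Put $r=\alpha(n+1)^{1/p}$, so that $\alpha(\log|x|)^{1/p}\le r$ on $\mathbb S_n$. Each cell contains at least $ce^{ndb}r^{-2d}$ separated cubes of side $r^2$, and $e^{ndb}\cT(r)\to\infty$.

By Proposition~\ref{prop:peaks}(b), with probability $1-o(1)$ a given cell meets $\cP_t(\alpha)$ for every $t\in I$. By Markov's inequality, with probability $1-o(1)$ at least half of the cells do. Almost surely, this happens for infinitely many $n$. Lemma~\ref{lem:thick} then gives $\sum_n\nu^n_{d(1-b)}(\cP_t(\alpha))=\infty$ for all $t\in I$. Hence $\Dim[\cP_t(\alpha)]\ge d(1-b)$, and we let $b\downarrow\fc\alpha^p/d$.

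\subsection{Proof of the upper bound in Theorem~\ref{thm:1}(i)}
Put $r=\alpha(n-1)^{1/p}$, and cover $\mathbb S_n$ by at most $Ce^{nd}r^{-2d}$ cubes of side $r^2$. The part of $\mathbb S_n$ inside one of them is covered by $Cr^{2d}$ unit cubes contained in $\mathbb S_n$. By Proposition~\ref{prop:peaks}(a), for large $n$,
\[
\E\,\nu_\rho^n\Big(\bigcup_{t\in I}\cP_t(\alpha)\Big)\le Ce^{n(d-\rho)}r^{2d}\cT(r)\le Cn^Ce^{n(d-\rho-\fc\alpha^p)} .
\]
This is summable for every $\rho>(d-\fc\alpha^p)\vee0$, which completes the proof of (i).

\subsection{Spatial asymptotics of the PAM}
We prove (ii). The function $\cT$ is eventually decreasing, so \eqref{eq:test} is finite exactly when $\sum_ne^{nd}\cT(f(e^n))$ is.

Suppose the sum is finite. Replacing $f(x)$ by $f(x)\wedge(1+\log x)^3$ keeps it finite, since $3p>1$, and only enlarges $\cP_t[f]$. Put $r_n=f(e^n)$. Cover $\{e^n\le|x|\le e^{n+1}\}$ by $Ce^{nd}r_n^{-2d}$ cubes of side $r_n^2$. By Proposition~\ref{prop:peaks}(a), this annulus meets $\bigcup_{t\in I}\cP_t[f]$ with probability at most $Ce^{nd}\cT(r_n)$. The Borel--Cantelli lemma gives boundedness.

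Suppose the sum is infinite, and put $r_n=f(e^{n+1})$. The indices with $r_n>n^3$ contribute a finite amount to $\sum e^{nd}\cT(r_n)$, and we discard them. For each remaining large $n$, the annulus $\{e^n<|x|<e^{n+1}\}$ contains at least $ce^{nd}r_n^{-2d}$ separated cubes of side $r_n^2$. Given $n_0$ and $\eta$, finitely many of these cubes with $n\ge n_0$ satisfy the hypothesis of Proposition~\ref{prop:peaks}(b). So with probability at least $1-\eta$, every $\cP_t[f]$ with $t\in I$ meets $\{|x|>e^{n_0}\}$. As $\eta$ and $n_0$ are arbitrary, (ii) follows.

For (iii), take $f$ with $\fc f(x)^p=d\log x+\kappa\log\log x$ for large $x$, where $\kappa$ is rational. The integrand in \eqref{eq:test} is then comparable to $x^{-1}(\log x)^{\gamma_d/p-\kappa}$. The integral is finite exactly when $\kappa>1+\gamma_d/p$. So the limit superior equals $1+\gamma_d/p$, which is the stated value. \qed

\section{Fluctuations of the maximum: Proof of Theorem~\ref{thm:2}}

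Fix $x\in\R$, and define $r=r_L$ by $\fc r^p=b_L+x$. Then $L^d\cT(r)\to e^{-x}$. Theorem~\ref{thm:3} gives $\P(\lambda(Q_L)\le r)\to\exp(-e^{-x})$, which is the Gumbel law for the eigenvalue.

Now fix $\eta>0$ and a compact $I\subset(0,\infty)$. Use the tiling in \eqref{eq:tile}, and apply Proposition~\ref{prop:comp} to all the cubes $B_i$ and $B_i^-$. The exceptional events have total probability at most $2L^de^{-(\fc+\eta_0)r^p}\to0$. By \eqref{eq:tile2}, with probability at least $1-\exp(-e^{-x})-o(1)$, none of them occurs and $\lambda^\circ>r\ge\lambda^\partial$. On that event, since $B_i^+\subset Q_{L+2r}$, we have for all $t\in I$
\[
e^{-\eta}\Theta_de^{t\lambda^\circ}\le M_L(t)\le e^\eta\Theta_de^{t(\lambda^\circ+C_1r^{-2})},\qquad\lambda^\circ\le\lambda(Q_L)\le\lambda^\circ+C_1r^{-2}.
\]
Letting $L\to\infty$, and then $x\to-\infty$ and $\eta\to0$, proves the first assertion. In particular $t^{-1}\log(M_L(t)/\Theta_d)-\lambda(Q_L)\to0$ in probability. Since $p\le1$, the Gumbel law passes from $\lambda(Q_L)$ to $M_L(t)$. \qed

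\appendix

\section{Regularity structures and the proof of Proposition~\ref{prop:gauge}}\label{app:RS}

We use the elliptic regularity structure for the Anderson Hamiltonian from \cite{Lab19}. Let $K$ be the compactly supported singular part of $\sG$ used there, so that $(1-\frac12\Delta)K=\delta_0-\mathsf r$ with $\mathsf r\in C_c^\infty$. For a small $\kappa>0$, the noise symbol $\Xi$ has degree $\alpha=-\frac d2-\kappa$, and the integration symbol $\mathcal I$ raises degrees by $2$. Put $\gamma=\frac d2+2\kappa$.

To a smooth function $f$ one associates the renormalised model $Z(f)=(\Pi,\Gamma)$. Its constants are $\hat c=c_\delta+O(1)$ and $\hat c'$, where $\hat c'=0$ if $d=2$ and $\hat c'=\mathfrak b\log\frac1\delta+O(1)$ if $d=3$. Write $\|Z\|_x$ for its norm on the ball of radius $2$ about $x$. We need three known facts.

\begin{enumerate}
\item[(R1)] $\|Z(f)\|_x$ depends only on $f$ in a ball of fixed radius about $x$. For every $n$, $\E\|Z(\xi_\delta)\|_x^n$ is bounded uniformly in $x$ and $\delta\le1$. See \cite[Section~4]{Lab19} and \cite{HP15,HL18}.
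\item[(R2)] Suppose $\|Z\|=\sup_x\|Z\|_x<\infty$. Let $\mathcal D^\gamma$ be the Banach space of uniformly bounded modelled distributions in the function-like sector. Let $\mathcal R$ be the reconstruction operator, which on $\mathcal D^\gamma$ extracts the coefficient of $\one$. Let $\mathcal M\Psi$ be the abstract convolution of $\Xi\Psi$ with $K$, truncated at degree $\gamma$. Then $\mathcal R\mathcal M\Psi=K*\mathcal R(\Xi\Psi)$ and
\[
\|\mathcal M\Psi\|_{\mathcal D^\gamma}+\|\mathcal R(\Xi\Psi)\|_{\mathcal C^\alpha}\le C(1+\|Z\|)^C\|\Psi\|_{\mathcal D^\gamma}.
\]
See \cite[Theorems 3.10, 4.7 and 5.12]{Hai14}.
\item[(R3)] We have $\mathcal R(\Xi\Psi)(x)=(\Pi_x(\Xi\Psi(x)))(x)$. Among the symbols $\tau$ that occur in $\Xi\Psi$, the value $(\Pi_x\tau)(x)$ is $f(x)$ for $\Xi$, is $-\hat c$ for $\Xi\mathcal I\Xi$, is $-\hat c'$ for $\Xi\mathcal I(\Xi\mathcal I(\Xi\mathcal I\Xi))$, and is $0$ otherwise. See \cite{HP15,HL18,Lab19}.
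\end{enumerate}

\begin{proof}[Proof of Proposition~\ref{prop:gauge}]
Take $f=(J\xi)_\delta$. For small $\eps$, the restriction of $J\xi$ to any ball of fixed radius is a white noise. By periodicity, $\|Z(f)\|$ is controlled by $O(R^d)$ local norms. So (R1) and Markov's inequality show that the constant $C(1+\|Z(f)\|)^C$ in (R2) is at most $\eps^{-1/8}$, with probability tending to $1$ uniformly in $\delta$. Also $\E\|F\|_{C^2(Q_R)}\le C\sqrt{\log R}$, since $F$ is a smooth stationary Gaussian field. Let $\cG$ be a compact set of probability at least $\frac12$ on which this bound on the model and (b) both hold.

On $\cG$, for complex $|z|<\eps^{1/4}$, the series $\Psi^z=\sum_{j\ge0}z^j\mathcal M^j\one$ converges in the complexification of $\mathcal D^\gamma$. It is holomorphic in $z$, has norm at most $2$, and solves $\Psi^z=\one+z\mathcal M\Psi^z$. Put $\psi^z=\mathcal R\Psi^z$. The fixed point equation forces
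\[
\Psi^z=\psi^z\big(\one+z\mathcal I\Xi+z^2\mathcal I(\Xi\mathcal I\Xi)+z^3\mathcal I(\Xi\mathcal I(\Xi\mathcal I\Xi))\big)+\sum_i\psi_i\big(X_i+z\mathcal I(\Xi X_i)\big)
\]
for some functions $\psi_i$, where symbols of degree above $\gamma$ are dropped. By (R3),
\[
z\mathcal R(\Xi\Psi^z)=\hat V^z\psi^z,\qquad\hat V^z=zf-z^2\hat c-z^4\hat c' .
\]
Hence $\psi^z=1+K*(\hat V^z\psi^z)$. Applying $1-\frac12\Delta$ gives $(\frac12\Delta+V^z(J\xi))\psi^z=\omega^z$, where
\[
\omega^z=\psi^z-1+z\,\mathsf r*\mathcal R(\Xi\Psi^z)+\big(z^2(\hat c-c_\delta)+z^4(\hat c'-\tilde c)\big)\psi^z .
\]
This is holomorphic in $z$. By (R2), $\|\psi^z-1\|_\infty+\|\omega^z\|_\infty\le C|z|\eps^{-1/8}$, which is at most $|z|\eps^{-1/4}$ for small $\eps$. Since $f$ is smooth and periodic, elliptic regularity shows that $\psi^z$ is smooth with bounded derivatives.
\end{proof}

\section{Macroscopic Hausdorff dimension}\label{app:dim}

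Let $\mathbb S_n=[-e^n,e^n)^d\setminus[-e^{n-1},e^{n-1})^d$. For $E\subset\R^d$ and $\rho>0$, let $\nu_\rho^n(E)$ be the infimum of $\sum_i(l_i/e^n)^\rho$ over finite covers of $E\cap\mathbb S_n$ by half-open cubes in $\mathbb S_n$ with sides $l_i\ge1$. Following \cite{BT92},
\[
\Dim[E]=\inf\Big\{\rho>0:\ \sum_{n\ge1}\nu^n_\rho(E)<\infty\Big\}.
\]
The next lemma is a variant of the thickness criterion in \cite[Proposition~4.4]{KKX17}.

\begin{lemma}\label{lem:thick}
Let $b\in(0,1)$ and $\rho=d(1-b)$. Suppose $\mathbb S_n$ contains $c_1e^{n\rho}$ disjoint cubes of side $e^{nb}$ that each meet $E$. Then $\nu_\rho^n(E)\ge c_1/C$, where $C$ depends only on $d$.
\end{lemma}

\begin{proof}
Pick one point of $E$ in each of these cubes. A cube of side $l\in[1,2e^n]$ contains at most $C(1+le^{-nb})^d$ of the points. This is at most $Cl^\rho$: the case $l\le e^{nb}$ is clear, and otherwise $l^de^{-ndb}=l^\rho(l/e^n)^{db}$. So every cover satisfies $C\sum_il_i^\rho\ge c_1e^{n\rho}$.
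\end{proof}

\end{document}
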